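# Saturation up to a root

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $G$ be a simple group of type $E$, and consider three dominant weights with sum in the root lattice. The *saturation conjecture* predicts that the tensor product of the corresponding representations contains the trivial one whenever the associated GIT quotient of three flag varieties is not empty. We prove this up to a small additive error, for arbitrary weights. In types $E_6$ and $E_7$, the product contains the trivial or the adjoint representation; indeed, an invariant appears once one of the weights is changed by at most a single root. In type $E_8$, the product contains one of the three smallest representations, of dimensions $1$, $248$ and $3875$. The proof combines a nonvanishing theorem for free quotients, a transfer of invariants from subgroups of maximal rank, and a rounding argument in a Bruhat–Tits building.

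**Contents**

0. Introduction
1. Statement, and a dichotomy
2. Free quotients
3. Transfer from subgroups of maximal rank
4. Rounding in the building
5. Proof of the theorem
6. Complements

## 0. Introduction

For a reductive group $G$ acting on a smooth polarized variety $(X,\mathcal L)$, the theorem of Guillemin and Sternberg [GS] identifies the invariant sections of $\mathcal L$ with the sections of a sheaf on $X/\!/G$, and Teleman [T] extends this to all cohomology. When $X$ is a product of three flag varieties, tensor product multiplicities thus become Riemann–Roch numbers of the quotient. These theorems leave a basic question open: is the quantization of a nonempty quotient nonzero?

For flag varieties, this is the saturation problem. Kapovich and Millson [KM1] conjectured a positive answer when $G$ is simply laced, under the necessary condition that the three weights add up to an element of the root lattice. Type $A$ is the theorem of Knutson and Tao [KT]. Type $D$ was settled in rank $4$ by Kapovich, Kumar and Millson [KKM], in ranks $5$ and $6$ by Kiers [Ki], and in general in a recent preprint of OpenAI [O]. For $E_6$, $E_7$ and $E_8$, the general theorem of [KM2] produces an invariant after the weights are *multiplied* by $36$, $144$ and $3600$, respectively.

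Here the weights are not rescaled. Two of them stay fixed, and we obtain an invariant by moving the third through a vector $\delta$ of the root lattice, where

$$|\delta|^2\le 2\ \text{ for } E_6 \text{ and } E_7,\qquad |\delta|^2\le 4\ \text{ for }E_8 .$$

Roots have squared length $2$. No regularity or size condition is imposed on the weights. The conjecture itself asks for $\delta=0$, and *we do not prove that*. For $E_6$ and $E_7$, ours is the last bound short of it.

The argument turns on the isotropy groups of the semistable locus (Section 1). If they are trivial, the quotient is dominated by a log Calabi–Yau pair with a zero-dimensional stratum, and a vanishing theorem supplies a section (Section 2). Otherwise, the triple of weights is already semistable for a proper subgroup $H$ of maximal rank. Section 3 shows that $H$-invariants give rise to $G$-invariants, by identifying a three-point function of the lattice vertex algebra with a Segre class on a quiver variety. What prevents an immediate induction is that the sum of the weights need not lie in the root lattice of $H$. In Section 4 we repair this by adding one root of $G$, chosen so that successive errors add at most in their squares. The induction is carried out in Section 5, and Section 6 describes what remains of the conjecture.

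*Notes.* (i) When $H$ is a torus, the transfer theorem (3.1) is the Parthasarathy–Ranga Rao–Varadarajan conjecture, proved for all groups by Kumar [Ku] and Mathieu [M]. Certain extensions along a single root are in [MPR].

(ii) Several tools are borrowed. The self-map of the building in Section 4 is due to Kapovich, Leeb and Millson [KLM1], [KLM2]. Configurations of flags are studied as log Calabi–Yau varieties in [GoS]. Quiver representations were applied to saturation in type $A$ in [DW] and [CG], and preprojective modules are also used in [O]. Residue formulae like (3.5) are familiar from the theory of shuffle algebras.

(iii) The preprint [O] is used only for the subgroup $D_8$ of $E_8$.

## 1. Statement, and a dichotomy

*Conventions.* Let $G$ be a simply connected, simply laced, complex simple group, with maximal torus $T$, Weyl group $W$, weight lattice $P$ and root lattice $Q$. We identify $E=P\otimes\mathbb R$ with its dual so that roots have squared length $2$.

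The letter $H$ denotes a connected reductive subgroup containing $T$, with Weyl group $W_H$ and root lattice $Q_H$. For any $\lambda\in P$, dominant or not, $V_H(\lambda)$ is the irreducible $H$-module with extremal weight $\lambda$. The subscript is dropped when $H=G$. We write $\operatorname{dist}_H(\nu,\eta)$ for the distance between the orbits $W_H\nu$ and $W_H\eta$; it is attained by the dominant representatives.

A triple $(\lambda,\mu,\nu)$ is *$H$-effective* if

$$\bigl(V_H(\lambda)\otimes V_H(\mu)\otimes V_H(\nu)\bigr)^H\neq0,$$

and *$H$-semistable* if some positive integral multiple of it is $H$-effective. Both notions depend only on the three $W_H$-orbits. Let $X_H(\lambda,\mu,\nu)$ be the product of the three orbits of extremal lines, polarized by $\mathcal L=\mathcal O(1,1,1)$. By the Borel–Weil theorem, effectivity means that $\mathcal L$ has a nonzero invariant section, and semistability means that $X_H^{ss}\ne\emptyset$.

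(1.1) THEOREM. *Let $G$ be of type $E$. Put $c=2$ for $E_6$ and $E_7$, and $c=4$ for $E_8$. Let $(\lambda,\mu,\nu)$ be $G$-semistable, with $\lambda+\mu+\nu\in Q$. For every $\eta\in P$ there is a weight $\nu'$ such that $(\lambda,\mu,\nu')$ is $G$-effective and*

$$\operatorname{dist}(\nu',\eta)^2\le \operatorname{dist}(\nu,\eta)^2+c .$$

The case of interest is $\eta=\nu$; the freedom in $\eta$ serves the induction.

(1.2) COROLLARY. *Under the same assumptions, $V(\lambda)\otimes V(\mu)\otimes V(\nu)$ contains the trivial or the adjoint representation in types $E_6$ and $E_7$. In type $E_8$, it contains an irreducible representation of dimension $1$, $248$ or $3875$.*

We shall use the classical cases of the conjecture.

(1.3) ([KT], [KKM], [Ki], [O]). *For a simply connected simple group of type $A$ or $D$, every semistable triple with sum in the root lattice is effective.*

*Maximal subgroups.* By [BdS], a proper subgroup $H$ is contained in one of the following types.

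| $G$ | Levi | semisimple |
|---|---|---|
| $E_6$ | $D_5$ | $A_5A_1,\ A_2A_2A_2$ |
| $E_7$ | $E_6$ | $D_6A_1,\ A_7,\ A_5A_2$ |
| $E_8$ | none | $D_8,\ E_7A_1,\ A_8,\ E_6A_2,\ A_4A_4$ |

Call these subgroups *maximal*. For the semisimple ones, $Q/Q_H$ has order $2$, $3$ or $5$, and every root of $G$ lying in $Q_H$ is a root of $H$.

(1.4) LEMMA. *Let $(\lambda,\mu,\nu)$ be $G$-semistable, and $X=X_G(\lambda,\mu,\nu)$. At least one of the following holds:*

(a) *$X^{ss}\to X/\!/G$ is a principal bundle for the adjoint group $G_{\rm ad}$;*

(b) *some triple $(w_1\lambda,w_2\mu,w_3\nu)$, with $w_i\in W$, is $H$-semistable for a maximal $H$.*

*Proof.* Closed orbits in $X^{ss}$ have reductive stabilizers. If these are all trivial in $G_{\rm ad}$, Luna's slice theorem gives (a).

If not, a semisimple element $s\ne1$ of $G_{\rm ad}$ fixes a point $x\in X^{ss}$. We may assume that $s$ comes from $T$. Each component of the fixed locus of $s$ in a flag variety is the orbit of a $T$-fixed point under the connected centralizer of $s$. If the maximal subgroup $H$ contains that centralizer, then $x$ lies in some $X_H(w_1\lambda,w_2\mu,w_3\nu)$. A $G$-invariant section of $\mathcal L^N$ which is nonzero at $x$ restricts to a nonzero $H$-invariant section there. □

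## 2. Free quotients

(2.1) PROPOSITION. *In case* (1.4.a), *if $\lambda+\mu+\nu\in Q$, the triple is $G$-effective.*

The quotient $Y=X/\!/G$ is now smooth and projective. The center of $G$ acts trivially on $\mathcal L$, which therefore descends to an ample line bundle $L$ on $Y$. By the quantization theorem [GS], [T, 3.2.a], it suffices to show that $H^0(Y;L)\ne0$. We may assume $\dim Y>0$. The following extension of Kollár's vanishing theorem will be applied.

(2.2) ([A]; [Fu, Thm. 6.3]). *Let $f:V\to Y$ be a morphism of projective varieties, with $V$ smooth, and let $\Delta\subset V$ be a reduced simple normal crossing divisor. For $L$ ample on $Y$ and $i>0$, we have $H^i\bigl(Y;L\otimes f_*\mathcal O(K_V+\Delta)\bigr)=0$.*

*A log Calabi–Yau model.* Let $\mathcal B$ be the variety of Borel subgroups, and $U\subset\mathcal B^3$ the preimage of $X^{ss}$. The reduced divisor $\partial\subset\mathcal B^2$ of non-opposite pairs has class $(\rho,\rho)$. Its three pull-backs under

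$$j:\mathcal B^3\to(\mathcal B^2)^3,\qquad (B_1,B_2,B_3)\mapsto\bigl((B_1,B_2),(B_2,B_3),(B_3,B_1)\bigr)$$

thus add up to an anticanonical divisor $D$. A rational top form $\omega$ with divisor $-D$ is $G$-invariant, since $G$ has no characters.

Over $U$, the map $j$ is transverse to the $G^3$-orbits. To see this, note that a conormal vector to the $G$-orbit of $(B_i,B_{i+1})$ has the form $(\xi_i,-\xi_i)$, with $\xi_i$ in both nilradicals. A triple of such vectors pulls back to zero only if $\xi_1=\xi_2=\xi_3$. This common element then lies in the infinitesimal stabilizer of a point of $X^{ss}$, so it vanishes. Consequently $G^3\times U\to(\mathcal B^2)^3$ is a smooth morphism.

Choose a reduced word $i_1\dots i_N$ for the longest element of $W$. The Bott–Samelson variety $\mathcal Z\to\mathcal B^2$ parametrizes chains of $N+1$ Borel subgroups in which the $k$-th consecutive pair lies in a common minimal parabolic of type $i_k$. The loci where consecutive members coincide form a simple normal crossing divisor $\partial\mathcal Z$. Moreover, $K_{\mathcal Z}+\partial\mathcal Z$ is the pull-back of $K_{\mathcal B^2}+\partial$ [BK, §2.2].

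Let $\widehat U$ be the fiber product of $U$ and $\mathcal Z^3$ over $(\mathcal B^2)^3$. Its points are closed chains of $3N$ Borel subgroups. By transversality, $\widehat U$ is smooth and birational to $U$, and its boundary has simple normal crossings. The form $\omega$ lifts to a nowhere vanishing logarithmic form.

Now divide by $G_{\rm ad}$, and contract $\omega$ with $\det\mathfrak g$. We obtain a smooth projective variety $\widehat Y$, a reduced simple normal crossing divisor $\widehat D$, and a morphism $f:\widehat Y\to Y$, such that

$$K_{\widehat Y}+\widehat D\sim0,\qquad f_*\mathcal O=\mathcal O. \tag{2.3}$$

(2.4) LEMMA. *Every minimal stratum $Z$ of $(\widehat Y,\widehat D)$ is a point.*

*Proof.* $Z$ is smooth and projective, and its canonical bundle is trivial by adjunction. It is therefore enough to show that $Z$ is unirational.

The preimage of $Z$ in $\widehat U$ is an irreducible open subset of a variety $C$ of closed chains, in which each consecutive pair is required either to coincide or to be in a specified simple relative position. Following Deodhar [De], partition $C$ according to the relative positions of all members of the chain with respect to the first one. A nonempty piece is built from $\mathcal B$ by choosing the members one at a time. Each choice is a Zariski locally trivial fibration, with fiber a point, $\mathbb A^1$ or $\mathbb A^1-\{0\}$. Closing the chain is no further condition: it says that the last relative position is the identity.

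Thus $C$ is a finite union of locally closed rational varieties, and all its irreducible components are rational. □

*Proof of* (2.1). Let $z$ be a zero-dimensional stratum and $y=f(z)$. Blow up $z$, obtaining $V$ with exceptional divisor $S$, and write the reduced total transform of $\widehat D$ as $\Delta+S$. By (2.3), $K_V+\Delta\sim-S$, and the direct image of $\mathcal O(-S)$ on $Y$ is the ideal sheaf $\mathcal I_y$. Now (2.2) gives $H^1(Y;L\otimes\mathcal I_y)=0$. So $L$ has a section which does not vanish at $y$. □

## 3. Transfer from subgroups of maximal rank

(3.1) THEOREM. *An $H$-effective triple is $G$-effective.*

We shall write down one particular $G$-invariant trilinear form, and show that it is nonzero on the product of the three $H$-submodules.

*The three-point function.* We recall some facts from [FK] and [DL]. The lattice vertex algebra $\mathsf V_Q$ has a module $\mathsf V_{\lambda+Q}$ for each $\lambda\in P$, containing a vector $e^\lambda$ of weight $\lambda$. The Lie algebra $\mathfrak g$ acts, locally finitely, by zero modes. The root vector of weight $-\beta$ is

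$$F_\beta=\operatorname{Res}_x Y(e^{-\beta},x).$$

It kills $e^\lambda$ whenever $(\beta,\lambda)\le0$, so $e^\lambda$ generates a copy of $V(\lambda)$.

Suppose that $\lambda+\mu+\nu\in Q$. Then $\mathsf V_{\nu+Q}$ is contragredient to $\mathsf V_{\lambda+\mu+Q}$, and the lattice intertwining operator $\mathcal Y$ defines a $\mathfrak g$-invariant trilinear form

$$\tau(a,b,c)=\langle c,\mathcal Y(a,1)b\rangle\quad\text{on}\quad V(\lambda)\otimes V(\mu)\otimes V(\nu).$$

Let $\beta_1,\dots,\beta_k$ be roots with sum $\lambda+\mu+\nu$. The usual product formula for vertex operators shows that $\tau(e^\lambda,F_{\beta_k}\cdots F_{\beta_1}e^\mu,e^\nu)$ is a nonzero constant times

$$\operatorname{Res}\ \prod_{a<b}(x_b-x_a)^{(\beta_a,\beta_b)}\prod_a x_a^{-(\beta_a,\mu)}(1-x_a)^{-(\beta_a,\lambda)} . \tag{3.2}$$

The residue is the coefficient of $(x_1\cdots x_k)^{-1}$ in the expansion for $|x_1|<\dots<|x_k|<1$.

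Assume from now on that the triple is $H$-effective. Using $W_H$, we make $\lambda$ and $\mu$ dominant and $\nu$ antidominant for $H$. Then

$$v:=\lambda+\mu+\nu=\sum v_i\alpha_i$$

is a nonnegative integral combination of the simple roots $\alpha_i$ *of $H$*. Put $\lambda_i=(\lambda,\alpha_i)$ and $\mu_i=(\mu,\alpha_i)$. Theorem (3.1) follows from the next statement, in which $G$ no longer appears.

(3.3) PROPOSITION. *The residue* (3.2) *is nonzero for some sequence of simple roots of $H$ with sum $v$.*

*Quiver varieties.* Let $\Pi$ be the preprojective algebra of the Dynkin graph of $H$; it is finite-dimensional. Fix a graded vector space $\mathsf W$ with $\dim\mathsf W_i=\mu_i$. For a dimension vector $u$, Nakajima's variety $\mathfrak M(u)$ classifies representations $\mathcal V$ of the doubled graph, with graded maps $a:\mathsf W\to\mathcal V$ and $b:\mathcal V\to\mathsf W$, subject to the moment map equation. The stability condition is that $\ker b$ contain no nonzero subrepresentation. The tautological bundles are also denoted $\mathcal V_i$. We use the following facts.

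(i) $\mathfrak M(u)$ is smooth, of dimension $2(\mu,u)-(u,u)$. The locus $\mathfrak L(u)$ where $a=0$ is projective, of pure dimension half of that. Its points are the $\Pi$-modules equipped with a map $b$ which is injective on the socle [N1].

(ii) The Hecke correspondence $\mathfrak P_i\subset\mathfrak M(u)\times\mathfrak M(u+\alpha_i)$, which classifies inclusions $\mathcal V\subset\mathcal V'$, is smooth and of half the dimension of the product. Convolution with it defines operators $f_i$ on $\bigoplus_u H_{\rm top}(\mathfrak L(u);\mathbb Q)$. They generate this whole space from the class $[\mathrm{pt}]$ of $\mathfrak L(0)$ [N2, §§5, 10].

(iii) There is a $\Pi$-module of dimension $v$ whose socle has dimension at most $\mu_i$, and whose top has dimension at most $\lambda_i$, at every vertex $i$.

Fact (iii) is where effectivity enters. The multiplicity of $V_H(\lambda+\mu-v)$ in $V_H(\lambda)\otimes V_H(\mu)$ counts the elements of weight $-v$ in the crystal $B(\infty)$ with $\varepsilon_i\le\lambda_i$ and $\varepsilon_i^*\le\mu_i$ for all $i$ [Ka]. By [KS], the elements of weight $-v$ are the components of the variety of $\Pi$-modules of dimension $v$, and $\varepsilon_i$, $\varepsilon_i^*$ are the generic dimensions of the top and the socle.

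Consider the bundle $\mathcal E=\bigoplus_i\mathcal V_i^{\oplus\lambda_i}$ and its Segre class $s(\mathcal E)=c(\mathcal E)^{-1}$.

(3.4) LEMMA. *If $\beta_a=\alpha_{i_a}$, the residue* (3.2) *equals, up to sign, the integral of $s(\mathcal E)$ over $f_{i_k}\cdots f_{i_1}[\mathrm{pt}]$.*

*Proof.* On $\mathfrak M(u)$, the maps leaving and entering the vertex $i$ form a complex

$$\mathcal V_i\longrightarrow \mathsf W_i\oplus\bigoplus_{j\sim i}\mathcal V_j\longrightarrow\mathcal V_i .$$

By stability, the first map is injective on fibers; call its cokernel $\mathcal C$.

To enlarge $\mathcal V$ by one dimension at $i$, we must specify the images of the new vector, modulo those of $\mathcal V_i$. This is an element of $\mathcal C$. Stability requires it to be nonzero, and the moment map equation requires it to vanish in $\mathcal V_i$. So $\mathfrak P_i$ is the zero scheme of $\mathcal O(-1)\to\mathcal V_i$ in the bundle $\mathbb P(\mathcal C)$ of lines, and $\mathcal O(-1)=\mathcal V'_i/\mathcal V_i$. By (i) and (ii), this zero scheme has the expected dimension.

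Put $x=c_1(\mathcal O(1))$, and let $y_{j,r}$ be the Chern roots of $\mathcal V_j^*$. The push-forward from $\mathfrak P_i$ to $\mathfrak M(u)$ of a polynomial $g(x)$ is then

$$\operatorname{Res}_x\ g(x)\,\frac{\prod_r(x-y_{i,r})^2}{x^{\mu_i}\prod_{j\sim i}\prod_r(x-y_{j,r})}, \tag{3.5}$$

expanded for large $x$. The Chern roots of $\mathcal V'^*$ are those of $\mathcal V^*$ together with $x$. Starting from

$$s(\mathcal E)=\prod_{j,r}(1-y_{j,r})^{-\lambda_j},$$

we apply (3.5) and the projection formula $k$ times, and arrive at (3.2). □

*Proof of* (3.3). The case $v=0$ is trivial. Otherwise, by (ii) and (3.4), it suffices to find a component $Z$ of $\mathfrak L(v)$ with $\int_Zs(\mathcal E)\ne0$.

The module in (iii) admits a map $b$ injective on its socle, so it gives a point of $\mathfrak L(v)$. Let $Z$ be a component through that point. The bound on the top is an open condition, so it holds generically on $Z$.

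Let $I$ be the injective $\Pi$-module with socle $\mathsf W$. Sending a vector $m$ to the collection of all $b(pm)$, for paths $p\in\Pi$, embeds $\mathcal V$ in $I$, and a point of $\mathfrak L(v)$ is determined by the resulting submodule. In particular, $\mathcal E|_Z$ is a subbundle of the trivial bundle with fiber $J=\bigoplus_i I_i^{\oplus\lambda_i}$. Hence $\int_Zs(\mathcal E)$ is the top self-intersection number of the pull-back of the hyperplane class under

$$\mathbb P(\mathcal E|_Z)\longrightarrow\mathbb P(J).$$

A vector in $\mathcal E$ consists of $\lambda_i$ elements of $\mathcal V_i$ for each $i$. In view of the bound on the top, general such elements generate $\mathcal V$ as a submodule of $I$, and so determine the point of $Z$. The displayed map is therefore generically injective, and the intersection number is positive. □

## 4. Rounding in the building

In this section $G$ is of type $E$, and $H$ is a *semisimple* maximal subgroup. Dominance refers to $H$.

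(4.1) PROPOSITION. *Let $(\lambda,\mu,\nu)$ be a dominant, $H$-semistable triple whose sum $\sigma$ lies in $Q$ but not in $Q_H$. For every dominant $\eta\in P$ there is a root $\gamma$ of $G$ such that*

(a) *$(\lambda,\mu,\nu+\gamma)$ is $H$-semistable;*

(b) *$\sigma+\gamma\in Q_H$;*

(c) *$(\nu-\eta,\gamma)\le0$.*

We begin with an observation on the affine Weyl group $Q\rtimes W$ of $G$, acting on $E$.

(4.2) LEMMA. *Let $w\in Q\rtimes W$ fix a point $x$ of a closed alcove. Then $w$ moves some vertex $y\in P$ of that alcove by at most $\sqrt2$, unless $G=E_8$ and $x$ is the vertex with stabilizer of type $D_8$. In the latter case, the points of $P$ which share an alcove with $x$ are the $x\pm e_i$, for an orthonormal basis $e_1,\dots,e_8$.*

*Proof.* The stabilizer of $x$ is generated by a proper subset $\Sigma$ of the affine Dynkin diagram. The vertices in $P$ correspond to the special nodes, which are leaves of the diagram. If a special node is outside $\Sigma$, its vertex is fixed. If its component in $\Sigma$ is a chain, the orbit of its vertex is a regular simplex whose edges are roots. In both cases we are done.

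We may thus assume that $\Sigma$ contains the branch node and its three neighbors. If $\Sigma$ omits a node on an arm ending in a special node, that special node will do. The only remaining possibility is that $G=E_8$ and $\Sigma$ omits just the end of the arm of length two. Then $\Sigma=D_8$, and the special node is its vector node. □

*The building.* Let $\mathcal X$ be the Bruhat–Tits building of a split group with the root system of $H$, over a non-archimedean local field. Its apartments are copies of $E$, with walls $(\alpha,\cdot)\in\mathbb Z$ for the roots $\alpha$ of $H$, and with transition maps in $Q_H\rtimes W_H$. An ordered pair of points has a dominant vector distance $d(x,y)\in E$. We need the following result.

(4.3) ([KLM1], [KLM2]; see also [KM2]). *A dominant triple $(\lambda,\mu,\nu)$ is $H$-semistable if and only if there are points $x_0,x_1,x_2\in\mathcal X$ with*

$$d(x_0,x_1)=\lambda,\qquad d(x_1,x_2)=\mu,\qquad d(x_2,x_0)=\nu .$$

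The points in (4.3) need not be vertices.

The transition maps preserve the alcoves of $G$, which refine those of $H$. They therefore define a subdivision of $\mathcal X$, whose closed maximal simplices we call *cells*. Any two cells lie in a common apartment. Let $\operatorname{St}(x)$ be the union of the cells containing $x$.

Similarly, $P\subset E$ defines a set of *lattice points* in $\mathcal X$. Each has a well-defined *type* in $P/Q_H$, and the vector distance between two lattice points is congruent to the difference of their types.

*Pushing around a triangle.* Fix a triangle as in (4.3), and extend its sides towards chambers at infinity $\xi_1,\xi_2,\xi_3$. Any cell lies in an apartment containing $\xi_1$, which we identify with $E$ so that $\xi_1$ is the dominant chamber. Translation by $\lambda$ in such apartments gives a well-defined map $\phi_1:\mathcal X\to\mathcal X$. It carries cells isometrically onto cells, so it does not increase distances. It preserves lattice points, and adds $\lambda$ to their types.

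Define $\phi_2$ and $\phi_3$ in the same way, from $(\xi_2,\mu)$ and $(\xi_3,\nu)$. Then $\phi=\phi_3\phi_2\phi_1$ fixes $x_0$ and preserves $\operatorname{St}(x_0)$.

Let $C$ be a cell containing $x_0$. In an apartment containing $C$ and $\phi(C)$, the restriction of $\phi$ to $C$ is given by an element of $Q\rtimes W_H$ which fixes $x_0$. This is where the assumption $\sigma\in Q$ is used.

(4.4) LEMMA. *There is a point $m\in\operatorname{St}(x_0)$ such that, for every $k\ge0$, the vector $d(\phi^{k+1}m,\phi^km)$ is a root of $G$ congruent to $-\sigma$ modulo $Q_H$.*

*Proof.* For a lattice point $y$, the vector $d(\phi y,y)$ lies in $-\sigma+Q_H$. It is thus a nonzero element of $Q$, and is a root if its length is at most $\sqrt2$. Displacement does not increase along an orbit of $\phi$. So any lattice point of $\operatorname{St}(x_0)$ which is moved by at most $\sqrt2$ can serve as $m$.

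By (4.2), such a point exists except in one situation: $G=E_8$, the vertex $x_0$ has type $D_8$, and every lattice point of $\operatorname{St}(x_0)$ is moved by exactly $2$. Assume this, and take $x_0$ as the origin in each apartment through it.

Call *midpoint* a point which, in such an apartment, has the form $(e+e')/2$, where $e,e'\in\{\pm e_i\}$ and $e-e'$ is a root of $H$. This does not depend on the apartment. Midpoints exist: since $|Q/Q_H|\le5$, two of the eight vectors $e_i-e_1$ are congruent modulo $Q_H$. The points $0$, $(e+e')/2$ and $e$ lie in a common cell, and $\phi$ takes midpoints to midpoints. It is therefore enough to treat $k=0$ for an arbitrary midpoint $m$.

Choose an apartment $A$ containing $x_0$, $m$ and $\phi m$, and write

$$m=(e+e')/2,\qquad \phi m=(f+f')/2 .$$

Some apartment $A'$ contains both simplices $\{x_0,m,e\}$ and $\{x_0,\phi m,\phi e\}$. An isomorphism $A'\to A$ fixing $A\cap A'$ takes $\phi e$ to a lattice point of $\operatorname{St}(x_0)$ at distance $1/\sqrt2$ from $\phi m$, hence to $f$ or $f'$. That point is at distance $2$ from $e$, so it equals $-e$. Comparing types, we also see that $2e\equiv-\sigma$ modulo $Q_H$.

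In the same way, $-e'\in\{f,f'\}$, and so $\phi m=-m$. The vector from $\phi m$ to $m$ is the root $e+e'=2e-(e-e')$, which is congruent to $-\sigma$. □

*Proof of* (4.1). Take $m$ as in (4.4). For $k\ge1$, set

$$y_0=\phi^km,\qquad y_1=\phi_1y_0,\qquad y_2=\phi_2y_1,\qquad y_3=\phi_3y_2=\phi^{k+1}m .$$

The first two sides of the triangle $y_0y_1y_2$ are $\lambda$ and $\mu$. We compute the third.

Since $k\ge1$, we can write $y_0=\phi_3y_2'$, where $y_2'$, like $y_2$, lies in $\operatorname{St}(x_2)$. Let $A\cong E$ be an apartment containing $x_2$, $y_2$ and $\xi_3$, with $\xi_3$ dominant, and let $r:\mathcal X\to A$ be the retraction from $\xi_3$. The unipotent radical of the stabilizer of $\xi_3$ contains an element $u$ which fixes $x_2$ and takes $r(y_2')$ to $y_2'$. As $u$ commutes with $\phi_3$,

$$y_0=u\cdot z,\qquad\text{where } z=r(y_2')+\nu .$$

Let $M$ be the Levi subgroup whose roots are the roots of $H$ orthogonal to $\nu$. Write $u=u_Mu'$, where $u_M\in M$ and $u'$ is a product of root elements for positive roots $\beta$ with $(\beta,\nu)\ge1$. Each of these root elements fixes $x_2$, and hence fixes the half-space $(\beta,\cdot)\ge(\beta,x_2)$ of $A$. Because $r(y_2')$ and $x_2$ share a cell,

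$$(\beta,z)\ge(\beta,x_2)-1+(\beta,\nu)\ge(\beta,x_2).$$

So $u'$ fixes $z$, and $y_0=u_Mz$ lies in the extended building $M\cdot A$ of $M$. That building also contains $y_2$ and $y_3=y_2+\nu$.

Choose an apartment of $M\cdot A$ containing $y_3$ and $y_0$, with coordinates in which the vector $\gamma_k$ from $y_3$ to $y_0$ is $M$-dominant. Since $\nu$ is central for $M$, this apartment contains $y_2$ as well, and the vector from $y_2$ to $y_0$ is $\nu+\gamma_k$. By (4.4), $\gamma_k$ is a root of $G$ satisfying (b). By (4.3), it satisfies (a).

It remains to choose $k$ so that (c) holds. Put

$$\delta_k=r(\phi^km)-r(\phi^{k+1}m),$$

a vector which does not depend on the choice of $A$. The retraction takes the segment from $y_3$ to $y_0$ to a broken line whose velocities lie in $W_M\gamma_k$. So $\delta_k$ lies in the convex hull of $W_M\gamma_k$. As $\nu$ is central and $\eta$ and $\gamma_k$ are dominant for $M$, it follows that

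$$(\nu-\eta,\gamma_k)\le(\nu-\eta,\delta_k).$$

The partial sums of the $\delta_k$ telescope, and are bounded because the orbit of $m$ stays in $\operatorname{St}(x_0)$. The integers $(\nu-\eta,\gamma_k)$ therefore cannot all be positive. □

## 5. Proof of the theorem

*Proof of* (1.1). We treat $E_6$, $E_7$ and $E_8$ in that order. By (1.3), the statement of the theorem holds in types $A$ and $D$ with $c=0$.

In case (1.4.a), Proposition (2.1) allows us to take $\nu'=\nu$.

In case (1.4.b), we replace the weights by Weyl conjugates which are semistable for a maximal subgroup $H$. We choose $\eta$ in its $W$-orbit so that $|\nu-\eta|=\operatorname{dist}(\nu,\eta)$, and then make all four weights $H$-dominant. This last step does not increase $|\nu-\eta|$.

We claim that there is an $H$-semistable triple $(\lambda,\mu,\nu_1)$, with sum in $Q_H$, such that

$$|\nu_1-\eta|^2\le|\nu-\eta|^2+\epsilon, \tag{5.1}$$

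where $\epsilon=0$ if $H$ is a Levi subgroup and $\epsilon=2$ otherwise.

If $H$ is a Levi subgroup, semistability forces $\lambda+\mu+\nu$ into the real span of $Q_H$. The intersection of that span with $Q$ is $Q_H$, so $\nu_1=\nu$ will do. If $H$ is semisimple, either $\nu_1=\nu$ will do, or else (4.1) gives $\nu_1=\nu+\gamma$, and (5.1) follows from (4.1.c).

Now decompose $E$ orthogonally according to the simple factors and the center of $H$, and apply the theorem to each simple factor. This changes $\nu_1$ by an element of $Q_H$. We obtain an $H$-effective triple $(\lambda,\mu,\nu')$, with $\nu'\in P$ and

$$\operatorname{dist}_H(\nu',\eta)^2\le|\nu-\eta|^2+\epsilon+c(H),$$

where $c(H)$ is the sum of the constants of the factors. By (3.1), the triple is $G$-effective, and $\operatorname{dist}\le\operatorname{dist}_H$.

The values of $\epsilon+c(H)$ can be read from the table in Section 1.

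- In $E_6$, all factors of $H$ are classical, so $\epsilon+c(H)\le2$.
- In $E_7$, either all factors are classical, or $H$ is the Levi subgroup $E_6$ and $\epsilon=0$. Again $\epsilon+c(H)\le2$.
- In $E_8$, at most one factor is exceptional, so $\epsilon+c(H)\le4$. □

*Proof of* (1.2). Take $\eta=\nu$, with $\nu$ and $\nu'$ dominant. Then $\delta=\nu-\nu'$ lies in $Q$, and $|\delta|^2\le c$. The product $V(\lambda)\otimes V(\mu)$ contains $V(-\nu')$. By the case $H=T$ of (3.1), $V(-\nu')\otimes V(\nu)$ contains $V(\delta)$.

The vectors of $Q$ of squared length $2$ are the roots. In $E_8$, those of squared length $4$ form a single Weyl orbit, the extremal weights of the representation of dimension $3875$. □

## 6. Complements

(6.1) *Example.* The transfer theorem fails if $G$ is not simply laced. Let $G=\operatorname{Spin}_5$, and let $H$ be the Levi subgroup of a short root $\alpha$. The triple $(\alpha,\alpha,\alpha)$ is $H$-effective, the invariant being the Lie bracket of $\mathfrak{sl}_2$. But $V(\alpha)=\mathbb C^5$, whose tensor cube has no invariant.

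The preceding sections also show where the remaining difficulty in the conjecture lies.

(6.2) PROPOSITION. *Assume the saturation conjecture for the simple factors of all proper subgroups $H\supset T$ of $G$, and let $(\lambda,\mu,\nu)$ be a counterexample for $G$. Then the stabilizer in $G_{\rm ad}$ of every semistable point is finite cyclic, and acts faithfully on the fiber of $\mathcal L$. At least one of these stabilizers is nontrivial.*

*Proof.* Let $s\ne1$ be a semisimple element fixing a semistable point, and $H$ its connected centralizer. As in (1.4), we may assume that the triple is $H$-semistable and that $s$ acts on the fiber through the character $-\sigma$, where $\sigma=\lambda+\mu+\nu$.

If $H$ were not semisimple, it would lie in a proper Levi subgroup, whose root lattice would contain $\sigma$. The triple would then be effective, by our assumption and (3.1). So $H$ is semisimple. Then $s$ comes from a vertex of the alcove, and $Q_H$ is the kernel of $s$ on $Q$. For the same reason as before, $\sigma\notin Q_H$, so $s$ acts nontrivially on the fiber.

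The stabilizer of a closed orbit thus contains no nontrivial torus. Being reductive, it is finite, so all semistable orbits are closed. Each stabilizer then embeds in $\mathbb C^\times$ through its action on the fiber. The last assertion is (2.1). □

(6.3) *Remark.* The proof in Section 5 gives the constant $2$ for $E_8$ as well, unless the subgroup $H$ is $E_7A_1$ or $E_6A_2$. Saturation for $E_6$ and $E_7$ would therefore remove the representation of dimension $3875$ from (1.2).
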